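\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newenvironment{proclaim}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newenvironment{defn}[1]{\par\medskip\noindent\textbf{#1.}\ }{\par\medskip}
\newcommand{\step}[1]{\par\smallskip\textsc{Step #1.}}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\one}{\mathbf 1}
\newcommand{\CHM}{CH\mathcal M}
\newcommand{\Sd}{\mathfrak S_d}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\real}{real}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\title{Motivic decomposition in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

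\begin{document}

\begin{abstract}
Corti and Hanamura lifted the decomposition theorem to relative Chow motives, assuming resolution of singularities, both of Grothendieck's standard conjectures, and Murre's conjecture. We prove that, over any field of characteristic $p$, the standard conjecture of Lefschetz type over $\overline{\F}_p$ is sufficient by itself, for existence and for uniqueness. It is also necessary. The main step is to show that it implies the finite-dimensionality of all Chow motives in characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We first explain the problem and what was known about it. We then state our results and describe the plan of the paper.

\subsection*{Motivation}

Let $f:X\to S$ be a projective morphism with $X$ smooth. The decomposition theorem \cite{BBD} gives, after extension to an algebraically closed field,
\[
Rf_*\Q_\ell\cong\bigoplus_{j,Z}\mathcal{IC}(V^j_Z)[\dim Z-j].\tag{$*$}
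\]
Here $Z$ runs over the irreducible closed subsets of $S$, and $V^j_Z$ is a local system on a dense open subset of $Z$. Corti and Hanamura \cite{CH} introduced the category $\CHM(S)$ of Chow motives over $S$. Their main theorem \cite[6.1]{CH} says that $(*)$ lifts to $\CHM(S)$, and that the lift is as unique as $(*)$ itself. It assumes resolution of singularities, the standard conjectures of Lefschetz and of Hodge type, and Murre's conjecture.

A lift has since been constructed for special morphisms. These include semismall maps \cite{dCM1}, morphisms of threefolds \cite{MS}, families with Tate fibres \cite{CDN}, the Hitchin system \cite{MSY}, and certain toroidal abelian fibrations \cite{BFIM}. Wildeshaus \cite{Wi} constructed intermediate extensions of Chow motives of abelian type, and reduced their existence in general to a relative form of the Kimura--O'Sullivan conjecture. In cohomology, the projectors are known to be motivated over $\mathbb C$ \cite{dCM3}, and their relation with a relative Lefschetz conjecture is studied in \cite{ACLS}.

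The standard conjectures only supply cycles with prescribed cohomology classes. To turn these into projectors in a Chow group, the approaches to the general case use a further conjecture, about rational equivalence. We show that in positive characteristic no such conjecture is needed.

\subsection*{Main results}

Fix primes $p\ne\ell$ and put $\F=\overline{\F}_p$. Consider the following statement.

\begin{proclaim}{(L)}
For every smooth projective variety over $\F$, the Lefschetz operator $\Lambda$ on $\ell$-adic cohomology is induced by an algebraic cycle with rational coefficients.
\end{proclaim}

\begin{proclaim}{Theorem 1}
\textup{(See 6.1 and 7.1.)} Let $k$ be any field of characteristic $p$. The following are equivalent.

\textup{(a)} Statement \textup{(L)}.

\textup{(b)} For every projective morphism $f:X\to S$ of quasiprojective varieties over $k$, with $X$ smooth, a decomposition $(*)$ lifts to $\CHM(S)$.

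When they hold, the perverse truncations of the motive of $X$, and the decomposition of its graded pieces according to supports, are independent of all choices.
\end{proclaim}

So in characteristic $p$ the entire conclusion of \cite[6.1]{CH} holds without Murre's conjecture, the conjecture of Hodge type, or resolution of singularities. The one remaining hypothesis cannot be weakened. We do not assume that homological and numerical equivalence agree. Along the way we prove:

\begin{proclaim}{Theorem 2}
\textup{(See 5.1 and 6.6.)} Assume \textup{(L)}. Over any field of characteristic $p$, every Chow motive is finite-dimensional in the sense of Kimura and O'Sullivan. Moreover parts \textup{(A), (B), (C)} of Murre's conjecture, as stated in \cite[3.6]{CH}, hold.
\end{proclaim}

We do not prove (L), or part (D) of Murre's conjecture. We have also not been able to prove the analogue of Theorem 1 in characteristic zero: \S5 uses Frobenius, and we know no substitute for it.

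The difficulty is to obtain a relation in a Chow group from a hypothesis on cohomology classes. We start from the vanishing of the $(n+1)$-st exterior power of the first Hecke operator for $GL_n$. This holds for motives, because Springer fibres are paved by affine spaces. By the geometric Langlands correspondence \cite{FGV,Ga}, an irreducible local system of rank $n$ on a complete curve is an eigenvalue of this operator. Using (L), we transfer the vanishing to a motive with that realisation, provided that its external powers have only scalar endomorphisms. This applies to generic cyclic covers of a given variety. Nearby cycles and Frobenius then lead back to the variety itself.

Several ingredients come from earlier work. Controlling the Chow groups of a generic member through the universal family is Voisin's method \cite{Vo}. Ayoub \cite{Ay1} used nearby cycles to pass from finiteness properties of hypersurfaces to those of general motives. Our use of Frobenius follows Katz--Messing \cite{KM}, Soul\'e \cite{So} and Kahn \cite{Ka}. Splitting off the smallest support first is the strategy of \cite{CH}, and we use weights in the manner of \cite{Wi}.

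\subsection*{Summary of contents}

\S2 collects the formalism. In \S3 we show that (L) makes the projector onto monodromy invariants algebraic. \S4 contains the argument with Hecke operators, and \S5 deduces finite-dimensionality over $\F$. In \S6 we prove the decomposition theorem and Theorem 2. \S7 proves the converse.

\section{Pure motives over a base}

This section is for reference. We place $\CHM(S)$ inside the triangulated category of motives, and record what we need on weights, the Fourier transform and finite-dimensional objects.

\subsection*{Conventions}

All fields have characteristic $p$ and all varieties are quasiprojective. Motives have coefficients in $R=\Q$ or in $R=\overline\Q\subset\Ql$. Passing from the first to the second tensors all groups of morphisms with $\overline\Q$.

\begin{defn}{2.1 Reminder}
For a variety $S$ over $k$, let $DM(S)$ be the category of constructible Beilinson motives, equivalently \'etale motives, over $S$ \cite{CD1}. It has the six operations, and a realisation $\real:DM(S)\to D^b_c(S\otimes\bar k,\Ql)$ which commutes with them \cite{Ay2,CD2}. Objects and morphisms spread out from generic points and descend to finitely generated fields. Extension of the ground field is faithful, and is an equivalence if purely inseparable.

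We put $\tw r=(r)[2r]$. For $a:U\to\operatorname{Spec}k$ we put $h(U)=a_*\one$, $h_c(U)=a_!\one$ and $T_U=a^*T$. For a point $z\in S$, the stalk and costalk of $M$ are $M_z=i_z^*M$ and $M^z=i_z^!M$, objects of $DM(k(z))$. For a motive $T$ over a field, $H^*(T)$ is the cohomology of its realisation.
\end{defn}

\subsection*{Weights}

\begin{defn}{2.2 Reminder}
$DM(S)$ has a bounded weight structure \cite{He,Bo}. The functors $f^*$, $f_!$, $\otimes$ preserve weights $\le0$, and $f^!$, $f_*$ preserve weights $\ge0$. If $M$ has weights $\le0$ and $N$ has weights $\ge0$, then $\Hom(M,N[1])=0$.

We denote the heart by $\CHM(S)$ and call its objects Chow motives. They are the direct summands of finite sums of objects $f_*\one\tw r$, with $f:X\to S$ projective and $X$ regular. The category of \cite{CH} is a full subcategory, closed under direct summands \cite{Ji}. Chow motives are preserved by proper direct image, smooth inverse image, duality, external products and field extension. By \cite{dJ}, a Chow motive on an open subset of $S$ is a summand of the restriction of a Chow motive on $S$.
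\end{defn}

\begin{proclaim}{2.3 Lemma}
Let $M,N\in DM(S)$ have weights $\le0$ and $\ge0$ respectively, and let $U\subset S$ be open, possibly empty.

\textup{(1)} The map $\Hom(M,N)\to\Hom(M|U,N|U)$ is surjective.

\textup{(2)} It is injective if $\Hom(M_z,N^z)=0$ for all $z\notin U$.

\textup{(3)} Every morphism $M\to N$ factors through a Chow motive.
\end{proclaim}

\begin{proof}
If $i$ is the inclusion of $S\setminus U$, there is an exact sequence
\[
\Hom(i^*M,i^!N)\to\Hom(M,N)\to\Hom(M|U,N|U)\to\Hom(i^*M,i^!N[1]).
\]
The last term is zero, which gives (1). A morphism which vanishes at a generic point vanishes on a neighbourhood, so the same sequence and noetherian induction give (2). For (3), use a triangle $N_0\to N\to N'$ with $N_0$ a Chow motive and $N'$ of weights $\ge1$.
\end{proof}

By \cite{BBD}, the realisation of a Chow motive is a sum of shifted simple perverse sheaves.

\begin{defn}{2.4 Definition}
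Let $Z\subset S$ be irreducible and closed. A Chow motive has \emph{type} $(j,Z)$ if its realisation is $G[-j]$, where $G$ is perverse and the support of each simple summand of $G$ is a component of $Z\otimes\bar k$. A motive with zero realisation has every type.
\end{defn}

\subsection*{The Fourier transform}

Take $R=\overline\Q$ and a nontrivial character $\psi$ of $\F_p$. Let $L_\psi$ be the $\psi$-summand of the direct image of $\one$ under the Artin--Schreier cover of $\A^1$. For $M\in DM(\A^N\times S)$ put $\Phi M=pr_{2!}(pr_1^*M\otimes L_\psi(x\cdot y))$.

\begin{proclaim}{2.5 Lemma}
$\Phi$ is an equivalence which commutes with inverse image in $S$ and preserves Chow motives. It takes the motive $i_*T$ supported on the zero section to the inverse image of $T$. The realisation of $\Phi[N]$ is exact for the perverse $t$-structure.
\end{proclaim}

\begin{proof}
We have $L_\psi(x+y)\cong L_\psi(x)\otimes L_\psi(y)$. Also $a_!L_\psi=0$, since the Artin--Schreier cover is again an affine line. Apart from base change and the projection formula, this is all that is used in the proof of the inversion formula \cite[1.2.2.1]{La1}. So $\Phi_\psi$ has inverse $\Phi_{\psi^{-1}}\tw N$. Both functors preserve weights $\le0$. By orthogonality they also preserve weights $\ge0$. The last assertion is \cite[1.3.2.3]{La1}, and the others are immediate.
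\end{proof}

\subsection*{Finite-dimensional objects}

\begin{defn}{2.6 Reminder}
(See \cite{Ki,AK}.) An object $M$ of $DM(k)$ is \emph{even} if $\bigwedge^dM=0$ for some $d$, and \emph{odd} if $\Sym^dM=0$ for some $d$. It has \emph{parity} $m$ if it is even or odd according as $m$ is. Parities add under tensor products and are preserved by duality. By the Cayley--Hamilton identity, every endomorphism of an even or odd object is algebraic over $R$.

A Chow motive is \emph{finite-dimensional} if it is the sum of an even and an odd motive. Its summands are then finite-dimensional, its endomorphisms are algebraic, and its homologically trivial endomorphisms are nilpotent. In particular it vanishes if its cohomology does, and it has parity $m$ if its cohomology lies in degrees $\equiv m\pmod 2$. Motives of curves are finite-dimensional.
\end{defn}

If $\varphi$ is an algebraic endomorphism of $M\in DM(S)$, a polynomial in $\varphi$ splits $M$ as $M'\oplus M''$, with $\varphi$ invertible on $M'$ and nilpotent on $M''$. We call $M'$ the \emph{invertible part} of $\varphi$.

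\section{The fixed part}

In this section $k$ is algebraically closed. We show that the monodromy invariants of a Chow motive are cut out by an algebraic cycle. In characteristic zero this is the basis of Andr\'e's deformation principle \cite{An}, and is proved using positivity. We replace positivity by a comparison of determinants.

\begin{proclaim}{3.1 Lemma}
Let $X$ be smooth, projective and connected, and suppose that $\Lambda$ is algebraic on $X$. Let $f:X\to S$ be a morphism to a projective variety, and $L$ the inverse image of an ample class. For every $r\geq 1$ there is an algebraic correspondence $\theta$ with $L^r\theta L^r=L^r$ on $H^*(X)$.
\end{proclaim}

\begin{proof}
\step1 Let $V=\bigoplus V^j$ be a finite-dimensional graded vector space with $\dim V^{-j}=\dim V^j$. Let $L$, $\eta$ be commuting operators of degree $2$, and put
\[
\delta(V)=\sum_{j>0}j\cdot\deg_t\det\bigl((\eta+tL)^j:V^{-j}\to V^j\bigr).
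\]
We claim that
\[
\delta(V)\le\sum_{r\ge1}r\cdot\rk(L^r|V).\tag{1}
\]
Choose a homogeneous Jordan basis for $L$. Give the vectors in a block of size $n$ the weights $a=1-n,3-n,\dots,n-1$, so that $L$ raises the weight by $2$. The span of the vectors of weight $\ge a$ depends only on $L$, so $\eta$ preserves it. Let $\eta_0$ be the part of $\eta$ which preserves the weight, and let $g$ be multiplication by $t^{a/2}$ in weight $a$. Then
\[
g^{-1}(\eta+tL)g=\eta_0+L+O(t^{-1/2}).
\]
So the $j$-th determinant has degree at most $(a_j-a_{-j})/2$, where $a_j$ is the sum of the weights of the basis vectors of degree $j$. Hence $\delta(V)\le\frac12\sum_v\deg(v)a(v)$, summed over the basis. On each block $\deg-a$ is constant and the weights add up to zero. A block of size $n$ therefore contributes
\[
\tfrac12\sum a^2=\frac{n^3-n}6=\sum_{r=1}^{n}r(n-r).
\]
This proves (1). Equality holds if $(\eta_0+L)^j:V^{-j}\to V^j$ is bijective for all $j$.

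\step2 Let $H=H^{*+\dim X}(X)$ and let $\eta$ be ample on $X$. Then equality holds in (1) for $H$. Indeed a decomposition $(*)$ gives $H=\bigoplus H^a(S,{}^p\mathcal H^b)$, where ${}^p\mathcal H^b$ is the perverse cohomology of $Rf_*\Ql[\dim X]$. The two hard Lefschetz theorems \cite[5.4.10 and \S6.1]{BBD} say that $L$ is a Lefschetz operator for the grading by $a$, and $\eta_0$ is one for the grading by $b$ (compare \cite{dCM2}). So $a$ is a weight grading for $L$, and $H$ is an $\mathfrak{sl}_2\times\mathfrak{sl}_2$-module. The diagonal $\mathfrak{sl}_2$ has raising operator $\eta_0+L$.

\step3 Let $\mathcal A\subset\End H$ be the graded $\Q$-algebra of algebraic correspondences, and $\mathcal N$ the ideal of numerically trivial ones. Since $\Lambda$ is algebraic, $\mathcal A$ contains the K\"unneth projectors \cite{Kl}. Hence all elements of $\mathcal N$ have trace zero on $H$, and $\mathcal N$ is nilpotent.

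Put $H'=\bigoplus_i\mathcal N^iH/\mathcal N^{i+1}H$. The inverse of $\eta^j:H^{-j}\to H^j$ lies in $\mathcal A$, so each summand of $H'$ has the same dimension in degrees $\pm j$. Determinants are multiplicative, so $\delta(H')=\delta(H)$. Steps 1 and 2 now give
\[
\sum r\cdot\rk(L^r|H)\le\sum r\cdot\rk(L^r|H').
\]
But $\rk(L^r|H')\le\rk(L^r|H)$ for each $r$. So these ranks are equal.

\step4 Put $W=L^r$. Numerical motives are semisimple \cite{Ja}, so there is $y\in\mathcal A$, of degree opposite to that of $W$, with $WyW\equiv W$ modulo $\mathcal N$. As $\mathcal N$ is nilpotent, some polynomial in $Wy$ without constant term is an idempotent $e=W\theta$ congruent to $Wy$. We have
\[
\rk(e|H)=\rk(e|H')=\rk(W|H')=\rk(W|H).
\]
So $e$ and $W$ have the same image, and $eW=W$.
\end{proof}

\begin{proclaim}{3.2 Proposition}
Assume that $\Lambda$ is algebraic for all smooth projective varieties over $k$. Let $U$ be smooth and connected, and $A\in\CHM(U)$. There are $T\in\CHM(k)$ and morphisms $\alpha:T_U\to A$, $\beta:A\to T_U$ such that, on a general stalk of $\real A$, the map $\alpha\beta$ is the equivariant projector onto the monodromy invariants.
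\end{proclaim}

\begin{proof}
The monodromy is semisimple, so this projector commutes with all endomorphisms of $A$. The statement therefore passes to summands. By 2.2 we may assume that $A=f_*\one|U$, where $S$ is a projective compactification of $U$, $X$ is smooth, projective and connected, and $f:X\to S$ is surjective. We may assume $s=\dim S>0$.

Put $T=h(X)$. Adjunction gives $\alpha:T_U\to A$ and $\beta':A\to T_U\tw s$. At a general point $u\in U(k)$ these are the restriction and Gysin maps of the fibre. By $(*)$, the image of $\alpha_u$ is the space of invariants. Dually, $\beta'_u$ is injective on the invariants and zero on their equivariant complement.

The composite $\beta'_u\alpha_u$ is multiplication by the inverse image of the class of $u$, a nonzero rational multiple of $L^s$. By 3.1 there is $\theta:T\tw s\to T$ with $\beta'_u\alpha_u\theta\beta'_u\alpha_u=\beta'_u\alpha_u$ in cohomology. So $\alpha_u\theta\beta'_u$ is the identity on the invariants. Take $\beta=\theta\beta'$.
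\end{proof}

\begin{proclaim}{3.3 Corollary}
If \textup{(L)} holds, then $\Lambda$ and the K\"unneth projectors are algebraic over every field of characteristic $p$.
\end{proclaim}

\begin{proof}
Taking norms, we may assume that the field contains $\F$. Spread a polarised variety of dimension $m$ out to a smooth projective family $Y\to U$, with $U$ smooth and connected over $\F$. Apply 3.2 to the motive $A$ of $Y\times_UY$, twisted by $\tw{m-1}$. The operators $\Lambda$ of the fibres form a global section of $\mathcal H^0(\real A)$. At a general point $u\in U(\F)$ it is the class of some $\lambda:\one\to A_u$. The morphism $\alpha\circ(\beta_u\lambda)_U:\one\to A$ has class $\Lambda$ at $u$, hence everywhere. The K\"unneth projectors are then algebraic by \cite{Kl}.
\end{proof}

\begin{proclaim}{3.4 Corollary}
Assume \textup{(L)}. Let $U$ be smooth and connected over $k$, with generic point $\xi$, and let $A,P\in\CHM(U)$.

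\textup{(1)} If $H^*(A_\xi)$ has a nonzero Galois invariant, there are $T\in\CHM(k)$ and morphisms $T_U\to A\to T_U$ whose composite has nonzero trace.

\textup{(2)} If there is a nonzero Galois equivariant map $H^i(P_\xi)\to H^j(A_\xi)$ for some $i,j$, then $A$ has an endomorphism which has nonzero trace at $\xi$ and factors through $P\otimes T_U$, for some $T\in\CHM(k)$.
\end{proclaim}

\begin{proof}
For (1), precompose $\alpha$ in 3.2 with a cycle inducing a K\"unneth projector of $T$. Up to sign, the trace is then the dimension of the invariants in the chosen degree.

For (2), spread out the Chow motive $P_\xi^\vee\otimes A_\xi$ and apply (1). By adjunction we get $A_\xi\to P_\xi\otimes T\to A_\xi$, with the same trace. Both morphisms extend to $U$ by 2.3(1).
\end{proof}

\section{Hecke operators and cyclic covers}

In this section $R=\overline\Q$. The aim is the following result, which is proved at the end, after a construction with Hecke operators and its application to cyclic covers.

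\begin{proclaim}{4.1 Theorem}
Assume \textup{(L)}. Let $X$ be smooth, projective and connected of dimension $m\ge1$ over $\F$, and $U$ the complement of an effective ample divisor. Then the natural map $h_c(U)\to h(U)$ factors through an object of $DM(\F)$ of parity $m$.
\end{proclaim}

\subsection*{Hecke eigensheaves}

Let $k$ be algebraically closed. Call a simple perverse sheaf \emph{geometric} if it is a constituent of the perverse cohomology of the realisation of a motive. Call a complex geometric if all its constituents are. By 2.2 and the decomposition theorem, a geometric simple perverse sheaf is, up to shift, a direct summand of the realisation of a Chow motive. It follows by d\'evissage that geometric complexes are stable under the six operations. On a stack we test the property on smooth charts.

Let $C$ be a smooth projective connected curve of genus $\ge2$ over $k$, and $\Bun_n$ the stack of vector bundles of rank $n$ on $C$. Consider the stack of inclusions $\mathcal E\subset\mathcal E'$ with cokernel of length one, at a point $x$. The Hecke functor $\mathrm H$ is inverse image along the map to $\mathcal E'$, followed by direct image along the map to $(x,\mathcal E)$.

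\begin{proclaim}{4.2 Theorem}
\textup{(Frenkel--Gaitsgory--Vilonen \cite{FGV}, Gaitsgory \cite{Ga}.)} For an irreducible $\Ql$-local system $E$ of rank $n$ on $C$, there is a perverse sheaf $\Aut_E$ on $\Bun_n$, simple on each component, such that $\mathrm H(\Aut_E)\cong E\boxtimes\Aut_E$ up to shift.
\end{proclaim}

If $E$ is geometric, then so is $\Aut_E$ on the components of large degree. This is visible in the construction \cite[3.1 and \S6]{FGV}. One tensors an inverse image of Laumon's sheaf, which is an intermediate extension of a symmetric power of $E$, with an Artin--Schreier sheaf. One then takes a direct image with compact supports along a representable map, descends along a smooth map, and takes an intermediate extension. All these steps preserve geometric objects. For the descent, restrict to a multisection over an open subset of the support and take the direct image.

For a character $\varepsilon$ of $\Sd$, descend $E^{\boxtimes d}$ to the locus of reduced divisors in the symmetric power $C^{(d)}$, using the permutation action twisted by $\varepsilon$. We denote the result by $E^{(d)}_\varepsilon$.

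\begin{proclaim}{4.3 Proposition}
Let $E$ be irreducible and geometric of rank $n$, let $C^\circ=C\setminus\{c\}$ for a point $c$, and let $d\ge1$. Over some algebraically closed extension of $k$, there are $P\in\CHM(C^{\circ(d)})$ and a character $\varepsilon$ such that:

\textup{(1)} the stalk of $P$ is zero at every divisor having a point of multiplicity $>n$;

\textup{(2)} at the generic point, a shift of $E^{(d)}_\varepsilon$ is a summand of $\real P$.
\end{proclaim}

\begin{proof}
\step1 Add a level structure along a large multiple of $c$. A given bounded open substack of $\Bun_n$ is then replaced by a smooth quasiprojective variety \cite[3.1]{Va}. In this way choose a connected variety $B$ of bundles of large degree, meeting the support of $\Aut_E$. Choose also a variety $B'$ containing all their upper modifications of length $d$ over $C^\circ$. The inverse images of $\Aut_E$ to $B$ and $B'$ are simple up to shift. Take $K\in\CHM(B')$ whose realisation has a shift of $\Aut_E$ as a summand.

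Let $Q$ parametrise the modifications $\mathcal E\subset\mathcal E'$ of length $d$ over $C^\circ$, with $\mathcal E\in B$. Let $\tilde Q$ parametrise these together with a complete flag of intermediate bundles. We have maps
\[
\nu:\tilde Q\to Q,\qquad q:Q\to B',\qquad\rho:Q\to C^{\circ(d)}\times B.
\]
Here $\nu$ and $\rho$ are projective, and $q\nu$ is smooth.

\step2 The map $\nu$ is small, and it is an $\Sd$-torsor over the reduced divisors \cite{La2}. The ring $\End(\nu_*\one)=CH_{\dim\tilde Q}(\tilde Q\times_Q\tilde Q)$ has the top-dimensional components as a basis. By smallness it does not change on restriction to the reduced divisors. So $\Sd$ acts on $\nu_*\one$, and this action realises to Springer's. Let $\Sigma$ be the summand of the sign character.

Consider a geometric point of $Q$. Let $\mu$ be the partition of $d$ formed by the lengths of the indecomposable summands of $\mathcal E'/\mathcal E$. The fibre of $\nu$ is a disjoint union of products of Springer fibres of type $A$. It is paved by affine spaces, so its motive is a sum of objects $\one\tw{-i}$. Its total cohomology is the representation induced from the trivial character of the Young subgroup of $\mu$ (see \cite{BM}, and \cite[1.5]{FGV} for its use in this setting). This contains the sign character only if all parts of $\mu$ are $1$.

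The stalks of $\mathcal E'/\mathcal E$ have at most $n$ generators. So if the divisor has a point of multiplicity $>n$, some part of $\mu$ is larger than $1$. The stalk of $\Sigma$ is then a summand of a sum of Tate motives, with zero realisation. Hence it is zero.

\step3 Put $P_1=\rho_*(\Sigma\otimes q^*K)$. This is a summand of $(\rho\nu)_*(q\nu)^*K$, hence a Chow motive. By proper base change it vanishes over the divisors in (1).

Over the reduced divisors, the inverse image of $R\rho_*q^*\Aut_E$ to $C^{\circ d}\times B$ is the $d$-fold Hecke transform of $\Aut_E$. By 4.2 this is a shift of $E^{\boxtimes d}\boxtimes\Aut_E$. The latter has only scalar endomorphisms, so any two descent data on it differ by a character of $\Sd$. On this locus $\real\Sigma$ is the sign local system. Therefore $\real P_1$ has a shift of $E^{(d)}_\varepsilon\boxtimes\Aut_E$ as a summand there, for some $\varepsilon$.

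\step4 It remains to remove the factor $B$, allowing for the possibility that $\Aut_E$ does not have full support. Shrink $B$ and embed it as a closed subvariety of $\A^b\times\A^N$, so that the support of $\Aut_E$ is dominant and generically finite over $\A^b$. Restrict $P_1$ to the geometric generic point of $\A^b$. There $\Aut_E$ becomes a nonzero sum of shifted skyscraper sheaves. Now apply $\Phi$ in the variables of $\A^N$, and restrict to the geometric generic point of the dual affine space. By 2.5 the result $P$ is a Chow motive satisfying (1) and (2).
\end{proof}

\subsection*{Cyclic covers}

Let $Z$ be smooth, projective and connected of \emph{even} dimension $m>0$ over $\F$. Let $\mathcal L$ be very ample, $r\ne p$ a prime, and $\chi$ a nontrivial character of $\mu_r$. Put $V=H^0(Z,\mathcal L^r)$.

For a section $s$ with smooth divisor $D_s$, defined over any extension of $\F$, let $Z_s$ be the cyclic cover $w^r=s$. Let $M_s$ be the $\chi$-summand of $h(Z_s)$. Its cohomology is that of a Kummer sheaf on the affine variety $Z\setminus D_s$, with or without compact supports. So it lies in degree $m$, and its dimension $n$ is the Euler characteristic of $Z\setminus D_s$. On replacing $\mathcal L$ by $\mathcal L^a$, this becomes a polynomial of degree $m$ in $a$. We assume, as holds for large $a$, that $n>0$.

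\begin{proclaim}{4.4 Proposition}
Assume \textup{(L)}. Then $\bigwedge^dM_s=0$ for $d=rn+1$.
\end{proclaim}

\begin{proof}
\step1 If $s_1,\dots,s_d$ are independent generic sections, then over $\F(V^d)$
\[
\End(M_{s_1}\otimes\dots\otimes M_{s_d})=R\cdot\mathrm{id}.\tag{2}
\]
To see this, let $\mathcal Z\to V$ be the universal cover $w^r=s(x)$, and put $Y=\mathcal Z\times_V\mathcal Z$. Every endomorphism is the restriction of a cycle of dimension $d\dim\mathcal Z$ on $Y^d$. Let $\mu_r^d$ act on $Y^d$ through the first factor of each $Y$. We may take the class of the cycle in an eigenspace on which all $d$ copies of $\mu_r$ act nontrivially.

Let $Y_0\subset Y$ be the locus $x=x'$. It is the union of the graphs of the elements of $\mu_r$. Since $V$ separates points, $Y\setminus Y_0$ is an affine bundle over the space of $(x,w,x',w')$ with $x\ne x'$. This space is a vector bundle over $Z\times Z\setminus\Delta$. By homotopy invariance, $\mu_r$ acts trivially on the Chow groups of the product of $Y\setminus Y_0$ with any variety. The localisation sequence now shows that our eigenspace is generated by cycles on $Y_0^d$. In the required dimension these are combinations of graphs, which act as scalars. This proves (2).

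\step2 We restrict the family to a curve on which the local monodromy is finite. Take a multiple $b\ge d$ of $r$. Let $s(t)=\sum_{j=0}^bv_jt^j$, with generic coefficients $v_j\in V$, and let $k_0=\F(V^{b+1})$. Let $S\subset\A^1_{k_0}$ be the open set where $D_{s(t)}$ is smooth. We get $M\in\CHM(S)$, whose realisation is a local system $E$ of rank $n$ in degree $m$. By Lagrange interpolation, $k_0(S^d)$ is purely transcendental over the field generated by $s(t_1),\dots,s(t_d)$. So (2) holds for $M^{\boxtimes d}$ at the generic point of $S^d$.

The family extends smoothly over $t=\infty$, since $r$ divides $b$. By \cite[XVII, 2.5]{SGA7}, a singular divisor $D_{s(t)}$ has just one singular point, an ordinary quadratic one. It is nondegenerate, also when $p=2$, because $m$ is even. The total divisor in $Z\times\PP^1$ is smooth by Bertini's theorem. So over $\bar k_0$ the family of covers has the \'etale local equation
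\[
w^r-x_1y_1-\dots-x_{m/2}y_{m/2}=\tau,
\]
where $\tau$ is a uniformiser on the base. The terms $x_iy_i$ change the vanishing cycles only by a shift and a twist, by the Thom--Sebastiani theorem \cite[4.5]{Il}. Hence inertia acts on the vanishing cycles through nontrivial characters of order $r$. It acts trivially on the classes coming from the special fibre. It follows that the local monodromy $T$ of $E$ is tame and satisfies $(T-1)(T^{r-1}+\dots+1)=0$.

Let $\pi:C\to\PP^1$ be a cyclic cover of degree $r$ over $\bar k_0$, of genus $\ge2$, ramified over all the singular members. Then $\pi^*E$ extends to a local system on $C$. Let $E_1$ be an irreducible local subsystem. It is geometric, of rank at most $n$.

\step3 Apply 4.3 to $E_1$, with $c$ a point over $\infty$. We get $P$ and $\varepsilon$ over an algebraically closed field $k_1\supset k_0$. Let $P'$ be the direct image of $P$ under the finite map $\pi^{-1}(S)^{(d)}\to S^{(d)}$. A divisor lying over $d\cdot x$ has at most $r$ points, so one of them has multiplicity $>n$. Therefore $P'$ vanishes at all the divisors $d\cdot x$.

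Let $\sigma:S^d\to S^{(d)}$ be the quotient map, and $A$ the $\varepsilon$-summand of $\sigma_*M^{\boxtimes d}$. Its generic realisation is $E^{(d)}_\varepsilon$ in degree $dm$, since $m$ is even. By 4.3(2) and Frobenius reciprocity, 3.4(2) applies to $P'$ and $A$ over $k_1$. We obtain an endomorphism $\varphi$ of $A$ which has nonzero trace at the generic point, and which is zero at the divisors $d\cdot x$.

\step4 Let $W\to S^d$ be the product of $d$ copies of our family of covers. The scheme $W\times_{S^{(d)}}W$ is the union of the translates of $W\times_{S^d}W$ under $\Sd$. So every endomorphism of $\sigma_*M^{\boxtimes d}$ has the form $\sum_gg\circ\sigma_*e_g$, with $g\in\Sd$ and $e_g\in\End(M^{\boxtimes d})$. Projecting to $A$ and averaging, we see that $\varphi$ is induced by an $\Sd$-equivariant endomorphism $e$ of $M^{\boxtimes d}$. This relative correspondence has two properties:

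(i) its trace at the generic point of $S^d$ is nonzero;

(ii) at the generic point of the small diagonal, it annihilates the $\varepsilon$-summand of $M^{\otimes d}$.

We may suppose that $e$ is defined over $k_0$. Indeed $e$ is defined, with these properties, over a finite extension of a purely transcendental extension $k'$ of $k_0$. Its norm to $k'$ still satisfies (i) and (ii), and Chow groups do not change from $k_0$ to $k'$.

By Step 2 and (i), $e$ is now a nonzero scalar on the generic fibre. Since $W\to S^d$ is smooth and projective, it is the same scalar on every fibre, by specialisation \cite[20.3]{Fu}. So (ii) says that the $\varepsilon$-summand of $M^{\otimes d}$ vanishes over $k_0(t)$. As $\Sym^dE\ne0$, the character $\varepsilon$ must be the sign. This proves the proposition for the generic section, and specialisation gives it for all $s$.
\end{proof}

\subsection*{Proof of Theorem 4.1}

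We use Ayoub's total nearby cycle functor $\Psi$ for schemes over $\F[[t]]$ \cite[\S10]{Ay2}. It preserves constructible motives and commutes with smooth inverse image and projective direct image. Over the base it is a symmetric monoidal functor $DM(\F((t)))\to DM(\F)$ \cite[10.19]{Ay2}.

Suppose first that $m$ is even. Take $Z=X$, and let $\mathcal L$ correspond to a large multiple of the given divisor, with equation $s_0$. Choose $s_1\in V$ with smooth divisor. The section $s=s_0^r+ts_1$ has smooth divisor over $\F((t))$. The cover $w^r=s$ is projective over $\F[[t]]$, and it is smooth along the open subset $U\times\mu_r$ of its special fibre. If $j$ is the inclusion of this open subset, we have $j^*\Psi\one=\one$. This gives $\mu_r$-equivariant maps
\[
j_!\one\to\Psi\one\to j_*\one.
\]
Take direct images to the point, and then $\chi$-summands. We find that $h_c(U)\to h(U)$ factors through $\Psi M_s$, which is even by 4.4.

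If $m$ is odd, take an elliptic curve $\Gamma$ and apply the even case to $U\times(\Gamma\setminus0)\subset X\times\Gamma$. The map $h_c(\Gamma\setminus0)\to h(\Gamma\setminus0)$ is the identity on the common summand $J=h^1(\Gamma)$. So $h_c(U)\otimes J\to h(U)\otimes J$ factors through an even object $G$. Since $J$ has nonzero dimension, $\one$ is a summand of $J\otimes J^\vee$. Hence $h_c(U)\to h(U)$ factors through the odd object $G\otimes J^\vee$.\qed

\section{Finite-dimensionality over $\overline{\F}_p$}

Theorem 4.1 controls a variety modulo its hyperplane sections. In this section we use Frobenius to remove that restriction, and draw two consequences for later use.

\begin{proclaim}{5.1 Theorem}
Assume \textup{(L)}. Every Chow motive over $\F$ is finite-dimensional.
\end{proclaim}

The identity functor of $DM(\F_q)$ has a tensor automorphism $F$ which acts on $h(X)$ as inverse image by Frobenius. This follows from Voevodsky's description of the category, since Frobenius commutes with all finite correspondences. If $F$ is algebraic on $M$, and $R=\overline\Q$, we write $M=\bigoplus M_\alpha$ for the decomposition into generalised eigenspaces. We also need the following consequence of Deligne's gcd theorem.

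\begin{proclaim}{5.2 Theorem}
\textup{(\cite[4.5.1]{De}; see \cite{KM}.)} Let $X$ be smooth, projective and geometrically connected of dimension $m\ge2$ over $\F_q$, and let $\alpha\in\overline\Q$. There is a smooth hypersurface section $D$, defined over some $\F_{q^a}$, such that $\alpha^a$ is not an eigenvalue of Frobenius on $H^{m-1}(D)/H^{m-1}(X)$.
\end{proclaim}

\begin{proof}[Proof of 5.1]
We may take $R=\overline\Q$. We show that $h(X)$ is finite-dimensional by induction on $m=\dim X$, and may assume $m\ge2$. Let $D$ be a smooth hypersurface section and $U=X\setminus D$. Write
\[
h_c(U)\xrightarrow{u}h(X)\xrightarrow{v}h(U),\qquad
h(D)\tw{-1}\xrightarrow{\gamma}h(X)\xrightarrow{\rho}h(D)
\]
for the natural maps. We have $\Hom(h_c(U),h(U))=CH^m(U\times U)$, and $z\mapsto vzu$ is the restriction of correspondences to $U\times U$. By 4.1, $vu$ factors through an object $G$ of parity $m$. We choose a finite field $\F_q$ over which all this is defined. Enlarging it only merges eigenspaces of $F$, which is harmless.

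\step1 \emph{$F$ is algebraic on $h(X)$.} By 2.6, a nonzero polynomial $P(F)$ vanishes on $G$, so $vP(F)u=0$. By the localisation sequence, $P(F)=b\rho+\gamma c$ for some $b$, $c$. By induction a second nonzero polynomial in $F$ vanishes on $h(D)$ and on $h(D)\tw{-1}$. The product of the two vanishes on $h(X)$.

It remains to show that each $h(X)_\alpha$ is finite-dimensional. For this we may choose $D$ depending on $\alpha$.

\step2 \emph{Let $A$ be a summand of $h(X)_\alpha$ over $\F$. If the induced maps $\rho:A\to h(D)$ and $\gamma:h(D)\tw{-1}\to A$ both factor through motives of parity $m$, then $A$ has parity $m$.}

Let $a_N$ denote the antisymmetriser on $N$ factors if $m$ is even, and the symmetriser if $m$ is odd. The projector $e_\alpha$ onto $h(X)_\alpha$ is a polynomial in $F$, so $ve_\alpha u$ factors through $G$. For large $N$, the correspondence $a_Ne_\alpha^{\otimes N}$ therefore vanishes on $U^N\times U^N$. Apply the localisation sequence and project to $A^{\otimes N}$. We get
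\[
a_N=\sum_{i=1}^N(b_i\rho_i+\gamma_ic_i)\quad\text{in }\End(A^{\otimes N}),
\]
where $\rho_i$ and $\gamma_i$ denote $\rho$ and $\gamma$ applied to the $i$-th factor.

By hypothesis there is $j$ with $\rho^{\otimes j}a_j=0$ and $a_j\gamma^{\otimes j}=0$. Expand the middle term of
\[
a_{2jN}=a_{2jN}\circ a_N^{\otimes2j}\circ a_{2jN}.
\]
Each summand either begins by applying $\rho$ to $j$ distinct factors, or ends by applying $\gamma$ to $j$ distinct factors. So each summand vanishes, and $a_{2jN}=0$ on $A^{\otimes2jN}$.

\step3 The maps $\rho$ and $\gamma$ connect $h(X)_\alpha$ only with $B=h(D)_\alpha$ and $B'=(h(D)\tw{-1})_\alpha$. These are finite-dimensional by induction. By the Weil conjectures and 2.6, they have parity $m$ unless $\alpha$ is a Weil number of weight $w\not\equiv m\pmod2$. Apart from that case, Step 2 applies to $A=h(X)_\alpha$.

\step4 Let $\alpha$ have weight $w\not\equiv m\pmod2$. Poincar\'e duality exchanges $\alpha$ and $q^m/\alpha$, so we may assume $w<m$. By the weak Lefschetz theorem and 5.2, we may enlarge $\F_q$ and choose $D$ so that $\rho:h(X)_\alpha\to B$ is bijective in cohomology. We now work over $\F$.

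Let $L$ be the class of $D$. The inverse of $\rho$ in cohomology is algebraic by (L), since it is induced by $(L^{m-w})^{-1}L^{m-w-1}\gamma$. Homologically trivial endomorphisms of $B$ are nilpotent, so there is $\sigma:B\to h(X)_\alpha$ with $\rho\sigma=1$. The map $\rho\gamma:B'\to B$ is induced by $L:H^{w-2}(D)\to H^w(D)$, with $w\le\dim D$. By (L) for $D$, and nilpotence for $B'$, there is $\lambda:B\to B'$ with $\lambda\rho\gamma=1$. Put
\[
\sigma'=\sigma+(\gamma-\sigma\rho\gamma)\lambda.
\]
Then $\rho\sigma'=1$ and $\sigma'\rho\gamma=\gamma$. So $e=1-\sigma'\rho$ is a projector with $\rho e=0$ and $e\gamma=0$. By Step 2 its image $A$ has parity $m$. Thus $h(X)_\alpha\cong A\oplus B$ is finite-dimensional.
\end{proof}

\begin{proclaim}{5.3 Corollary}
Assume \textup{(L)}.

\textup{(1)} If $T\in\CHM(\F)$ and $H^0(T)=0$, then $\Hom(\one,T)=0$.

\textup{(2)} For a variety $S$ over any field, every endomorphism of an object of $DM(S)$ is algebraic over $R$.
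\end{proclaim}

\begin{proof}
(1) A morphism $\one\to T$ is defined over a finite field, and factors through the eigenspace $T_1$. This is finite-dimensional with zero cohomology, so it is zero.

(2) First let $\varphi\in\End(T)$ with $T\in DM(\F)$. We use induction on the range of weights of $T$, starting from 5.1. Choose a triangle $T'\to T\to T''$, where $T'$ has weights $\le i$, $T''$ has weights $>i$, and both have smaller range. Since $\Hom(T',T'')=0$, the map $\varphi$ extends to an endomorphism of the triangle. If a polynomial $P$ annihilates it on $T'$ and on $T''$, then $P(\varphi)^2=0$.

In general, by spreading out and extending scalars, we may assume that $M\in DM(S)$ with $S$ a variety over $\F$. Let $T\in DM(\F)$ be the direct image of $\underline{\Hom}(M,M)$. Then $\End(M)=\Hom(\one,T)$, so composition embeds the ring $\End(M)$ in $\End(T)$.
\end{proof}

\section{Decomposition in $\CHM(S)$}

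In this section we assume (L), and $S$ is a variety over an arbitrary field $k$ of characteristic $p$. The coefficients are $\Q$ or $\overline\Q$. We prove the following.

\begin{proclaim}{6.1 Decomposition theorem}
Let $A\in\CHM(S)$, for instance $A=f_*\one$ with $f:X\to S$ projective and $X$ smooth.

\textup{(1)} There is a decomposition $A=\bigoplus_{j,Z}A_{j,Z}$ with $A_{j,Z}$ of type $(j,Z)$.

\textup{(2)} The subobjects ${}^p\tau_{\le m}A=\bigoplus_{j\le m,\,Z}A_{j,Z}$ do not depend on the decomposition.

\textup{(3)} Neither does the induced decomposition ${}^p\tau_{\le m}A/{}^p\tau_{\le m-1}A=\bigoplus_ZA_{m,Z}$.

\textup{(4)} On motives of type $(j,Z)$, taking the stalk at the generic point of $Z$ is a fully faithful functor.
\end{proclaim}

The theorem follows from two propositions, whose proofs occupy the rest of the section.

\begin{proclaim}{6.2 Proposition}
Every Chow motive on $S$ is a direct sum of motives $A_{j,Z}$, of type $(j,Z)$ and vanishing outside $Z$, and of a motive with zero realisation.
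\end{proclaim}

\begin{proclaim}{6.3 Proposition}
Let $A$ and $A'$ have types $(j,Z)$ and $(j',Z')$, with $j\le j'$, and let $y\in S$. Then $\Hom(A_y,A'^{\,y})=0$, unless $j=j'$ and $y$ is the generic point of both $Z$ and $Z'$.
\end{proclaim}

\begin{proof}[Proof of 6.1]
By 6.3 and 2.3(2), $\Hom(A,A')=0$ if $j<j'$, and also if $j=j'$ and $Z\ne Z'$. A motive with zero realisation has every type, so its identity is zero. Thus 6.2 gives (1).

Write the identity of $A$ as a matrix with respect to two decompositions. The vanishing shows that this matrix is triangular in $j$, and that its diagonal blocks are diagonal in $Z$. This gives (2) and (3).

A motive of type $(j,Z)$ has zero realisation outside $Z$, so it vanishes there. In (4) we may therefore take $S=Z$, and apply 6.3 and 2.3(1), (2).
\end{proof}

\subsection*{Existence}

The idea is to reduce a support to a point, and then to use the Fourier transform to turn a summand supported at that point into a constant one.

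\begin{defn}{6.4 Slices}
Let $z\in S$ have closure $Z$ of dimension $c$. Embed an affine neighbourhood of $z$ as a closed subvariety of $\A^c\times\A^N$, so that $z$ maps to the generic point of $\A^c$. Let $K$ be an algebraic closure of $k(z)$, hence of $k(\A^c)$. A Chow motive $A$ on $S$ gives, by base change, a Chow motive $A_K$ on $\A^N_K$. We take the rational point determined by $z$ as the origin.

The stalk and costalk of $A_K$ at the origin are the extensions to $K$ of $A_z$ and $A^z$. Perverse degrees are lowered by $c$. The skyscraper summands of $\real A_K$ at the origin come exactly from the summands of $\real A$ with support $Z$.
\end{defn}

\begin{proof}[Proof of 6.2]
By induction on the length of $\real A$, it suffices to split off one summand $A_{j,Z}$ with nonzero realisation. Let $Z$ be minimal among the supports occurring in $\real A$, with generic point $z$ and inclusion $i$.

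\step1 There are $T\in\CHM(k(z))$ and morphisms
\[
T\to A^z\to A_z\to T,\tag{3}
\]
the middle one being the natural map, whose composite has nonzero trace.

To find them, pass to the slice and to coefficients in $\overline\Q$. The realisation of $\Phi A_K$ has a constant summand. Apply 3.4(1) and then $\Phi^{-1}$. Since $\End(T_{\A^N})=\End(T)$, we get (3) over $K$. It is defined over a finite extension of $k(z)$. Replace $T$ by its direct image to $k(z)$, and the outer maps by their adjoints. This multiplies the trace by a positive integer. Finally, enlarge $T$ so that it has coefficients in $R$, and expand the outer maps in a basis of $\overline\Q$ over $R$. Some pair of components still gives a nonzero trace.

\step2 Enlarging $T$ again, we may assume that it is the generic stalk of some $\bar T\in\CHM(Z)$. By 2.3(1), the outer maps of (3) extend to $\bar T\to i^!A$ and $i^*A\to\bar T$. They give an endomorphism
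\[
\varphi:A\to i_*\bar T\to A.
\]
By (3) its realisation is not nilpotent, and by 5.3(2) it is algebraic. Its invertible part $A'$ has nonzero realisation and vanishes outside $Z$. By minimality, all summands of $\real A'$ have support $Z$.

\step3 We regard $A'$ as a Chow motive on $Z$. By 3.3, an endomorphism of $A'_z$ induces a nonzero K\"unneth projector. Extend it to $A'$ by 2.3(1). A morphism between intersection complexes in the same perverse degree is determined at the generic point. So the extension is the identity on one perverse cohomology sheaf and zero on the others. Its invertible part is the required summand.
\end{proof}

\subsection*{Uniqueness}

\begin{proclaim}{6.5 Lemma}
Let $U\subset S$ be open. Every $B\in\CHM(U)$ extends to a Chow motive $\bar B$ on $S$ whose realisation has no summand supported in $S\setminus U$.
\end{proclaim}

\begin{proof}
By 2.2, $B$ is the image of a projector of $A|U$, for some $A\in\CHM(S)$. Extend the projector to an endomorphism of $A$ and take its invertible part. This extends $B$. Now apply 6.2, and discard the summands $A_{j,Z}$ with $Z\subset S\setminus U$.
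\end{proof}

\begin{proclaim}{6.6 Proposition}
Let $K$ be any field and $T\in\CHM(K)$.

\textup{(1)} If $H^i(T)=0$ for all $i\le0$, then $\Hom(\one,T)=0$.

\textup{(2)} $T=\bigoplus T^i$, where $T^i$ has cohomology only in degree $i$ and has parity $i$.
\end{proclaim}

\begin{proof}
(1) By 2.1 we may assume that $K$ is the function field of a projective variety $Y$ over $\F$. Spread $T$ out to a smooth open subset on which its cohomology sheaves are local systems $V^i$, and extend it to $\bar T$ on $Y$ by 6.5. Then $\real\bar T=\bigoplus_{i>0}\mathcal{IC}(V^i)[-i]$. So the Chow motive $a_*\bar T$ over $\F$ has $H^0=0$. By 5.3(1), $\Hom(\one_Y,\bar T)=0$. This group surjects onto $\Hom(\one,T)$ by 2.3(1).

(2) If $T$ has zero cohomology, (1) applied to $T^\vee\otimes T$ shows that $T=0$. So 6.2 over $\operatorname{Spec}K$ gives the decomposition. A high exterior or symmetric power of $T^i$, according as $i$ is even or odd, has zero cohomology and therefore vanishes.
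\end{proof}

\begin{proof}[Proof of 6.3]
We may take $R=\overline\Q$. Let $Y$ be the closure of $y$, and $c=\dim Y$. By 2.3(3), a morphism $A_y\to A'^{\,y}$ factors through a Chow motive $T$. By 6.6(2) we may assume that $T$ has cohomology in a single degree $i$. We claim:

(a) $\Hom(T,A'^{\,y})=0$ if $i+c<j'$, or if $i+c=j'$ and $Y\ne Z'$;

(b) $\Hom(A_y,T)=0$ if $i+c>j$, or if $i+c=j$ and $Y\ne Z$.

If both groups are nonzero, these force $j'\le i+c\le j$. Then $j=j'$ and $Y=Z=Z'$, which proves the proposition.

It suffices to prove the claims on the slice at $y$. There (b) is dual to (a). By 2.5, the group in (a), after extension to $K$, is $\Hom(\one,B)$, where $B=T^\vee\otimes\Phi A'_K\in\CHM(\A^N_K)$. We have
\[
\real B=G[-N-e],\qquad e=j'-c-i\ge0,
\]
with $G$ perverse and semisimple. If $Y\ne Z'$, then $G$ has no constant summand.

Extend $B$ to $\bar B$ on $\PP^N$ by 6.5, and let $\bar G$ be the intermediate extension of $G$. Then $H^n(a_*\bar B)=H^{n-N-e}(\PP^N,\bar G)$. This vanishes for $n<e$. For $n=e$ it is $\Hom(\Ql[N],\bar G)$, which vanishes if $Y\ne Z'$. So in both cases of (a), the Chow motive $a_*\bar B$ has no cohomology in degrees $\le0$. By 6.6(1), $\Hom(\one,\bar B)=0$. By 2.3(1), $\Hom(\one,B)=0$.
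\end{proof}

\begin{proof}[Proof of Theorem 2]
Finite-dimensionality is 6.6(2). So is Murre's (A), the existence of a Chow--K\"unneth decomposition $h(X)=\bigoplus h^i(X)$. Part (B) says that $\Hom(\one,h^i(X)\tw r)=0$ for $i>2r$, which is 6.6(1). Part (C) says that the subgroups $\Hom(\one,({}^p\tau_{\le2r-\nu}h(X))\tw r)$ of $CH^r(X)$ are independent of the decomposition, which follows from 6.1(2).
\end{proof}

\begin{defn}{6.7 Remark}
Let $S$ be integral, and apply 6.5 to the unit motive of its regular locus. We obtain a Chow motive realising to the intersection complex of $S$. By 6.1(4), this extension of the unit motive is unique up to a unique isomorphism.
\end{defn}

\section{The converse}

We finish by showing that (L) is necessary. The link between isolated singularities and the operator $\Lambda$ is pointed out in the introduction of \cite{CH}. We give the argument for cones.

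\begin{proclaim}{7.1 Theorem}
Suppose that, over one field $k$ of characteristic $p$, the motive $f_*\one$ has a decomposition as in \textup{6.1(1)} for every projective $f:X\to S$ with $X$ smooth. Then \textup{(L)} holds.
\end{proclaim}

\begin{proof}
Let $Y$ be smooth, projective and connected of dimension $m\ge1$ over $\F$, with a very ample class $L$.

\step1 Let $f:X\to S$ be the contraction of the zero section in the total space of $L^{-1}$. It descends to a finite field. Regard it over $\F_p$, extend scalars to $k$, and apply the hypothesis. Then extend scalars to $\bar k$ and choose a component. We obtain $e\in CH_{m+1}(X\times_SX)$ over $\bar k$, whose realisation is a projector onto the part of $(*)$ supported at the vertex.

Now $X\times_SX$ is the union of the diagonal and $Y\times Y$. The realisation of $e$ vanishes away from the vertex, so $e$ is represented by a cycle on $Y\times Y$. Call this cycle $-\theta$. The normal bundle of $Y$ is $L^{-1}$, so $e$ acts as $L\theta$ on the stalk $H^*(Y)$ at the vertex.

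In cohomology, the map from the costalk to the stalk is $-L$. It is zero on the intersection complex of $S$, so $e$ is the identity on its image. Hence
\[
L\theta L=L.
\]
By specialisation we may take $\theta$ to be defined over $\F$.

\step2 By \cite[4-1]{Kl}, it suffices to show that the inverse of $L^{m-j}:H^j(Y)\to H^{2m-j}(Y)$ is algebraic for each $j<m$. By hard Lefschetz, $\theta L=1$ in degrees $\le m-1$, and $L\theta=1$ in degrees $\ge m+1$. This settles the case $j=m-1$.

For $j\le m-2$, take a smooth hyperplane section $\iota:D\to Y$ and write $L^{m-j}=\iota_*L^{m-1-j}\iota^*$. In the relevant degrees $\iota^*$ and $\iota_*$ are bijective, with the algebraic inverses $\theta\iota_*$ and $\iota^*\theta$. The middle factor has an algebraic inverse by induction on $m$.
\end{proof}

Theorems 6.1 and 7.1 together prove Theorem 1.

\end{document}
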